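# The fractal dimension of invasion percolation with trapping

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that trapping lowers the dimension of planar invasion percolation. On the triangular lattice, the expected number of sites invaded within distance $n$ of the origin is $n^{D+o(1)}$ for an exponent $D$ with $7/4<D<91/48$. The upper value is the dimension without trapping. On the square lattice, we show that trapping divides the probability of invading a distant site by a power of the distance. The proof turns trapping into an event involving all levels of the monotone coupling at once. We study this event with the stability estimate and the near-critical scaling limit of Garban, Pete and Schramm.

## 1. Introduction

### 1.1 Motivation

Invasion percolation was introduced in [CKLW, WW] to model the slow displacement of one fluid by another in a porous medium. Each site of a lattice receives a random weight, and a cluster grows by repeatedly absorbing the lightest site on its boundary. The growth has no parameter, but it produces a critical object. In the plane its volume within distance $n$ is governed by $n^2\pi(n)$, where $\pi(n)$ is the critical one-arm probability [Zh, Ja]. On the triangular lattice, $n^2\pi(n)=n^{91/48+o(1)}$ by [LSW].

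The physical model has one more rule. The displaced fluid is incompressible, so a pocket surrounded by the invader can no longer be entered. This rule is called **trapping**. Wilkinson and Willemsen [WW] found numerically that on the square lattice it lowers the fractal dimension from about $1.89$ to about $1.82$, and a similar value was measured experimentally [LZ]. Later simulations [KSS] suggested that the effect disappears on lattices of large coordination number, such as the triangular one, where the estimates are close to $91/48$.

This leaves two questions: does the invasion with trapping have a dimension, and is it smaller than $91/48$? We answer both positively on the triangular lattice.

### 1.2 Invasion with and without trapping

Consider the triangular lattice $\mathbb T$ or the square lattice $\mathbb Z^2$, with i.i.d. uniform weights $u_v\in[0,1]$ on the sites. We identify the sites of $\mathbb T$ with $\mathbb Z^2$ using the basis $(1,e^{i\pi/3})$. Distances are measured in the sup norm $\|\cdot\|$, and $\Lambda_r(v)=\{w:\|w-v\|\le r\}$, $\Lambda_r=\Lambda_r(0)$.

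**Definition 1.1.** The **ordinary invasion** starts from $\{0\}$. At each step it takes the site of least weight among the uninvaded neighbours of the invaded set. The **invasion with trapping** follows the same rule, except that only sites in the infinite component of the uninvaded set may be taken. The sets of sites eventually invaded are denoted by $I$ and $S$ respectively.

### 1.3 Links to the existing literature

- The rigorous theory of the ordinary invasion goes back to [CCN]. Its volume was determined, for bond invasion on $\mathbb Z^2$, by Zhang [Zh] and Járai [Ja], and its scaling limit on $\mathbb T$ was constructed in [GPS2]. These results do not estimate the loss caused by trapping.

- For the model with trapping, see [WW, PNM, KSS]. To our knowledge, neither the existence of its dimension nor its strict inequality with the ordinary dimension has been proved on any planar lattice.

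- Our main tool comes from Garban, Pete and Schramm [GPS]. Inside the near-critical window, large-scale connectivity changes only at a tight number of pivotal sites, and changes at other sites do not cascade upwards. We use their stability lemma, their device of switching sites one at a time in a convenient order, and their convergence theorem.

- Our gluing argument is modelled on Kesten's separation of arms [Ke, No]. Deducing an exponent from a scaling limit and approximate multiplicativity follows the pattern of [SW]. Strict inequalities between exponents were obtained by gaining a constant factor at each scale in [BN, DHS].

### 1.4 Main statements

**Theorem 1.2.** *On $\mathbb T$, there is an exponent $D$ with*
$$\frac74<D<\frac{91}{48}$$
*such that $\mathbf E|S\cap\Lambda_n|=n^{D+o(1)}$. Moreover, $\mathbf P[x\in S]\le\|x\|^{D-2+o(1)}$, and almost surely $|S\cap\Lambda_n|\le n^{D+o(1)}$.*

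The dimension thus differs from that of critical clusters and from that of their hulls. In particular, the equality with $91/48$ suggested by simulations on $\mathbb T$ does not hold. The polynomial loss requires no conformal invariance, so we also obtain it in the original setting of [WW].

**Theorem 1.3.** *On $\mathbb T$ and on $\mathbb Z^2$, there are $c,C>0$ such that, for all $x\neq0$,*
$$\mathbf P[x\in S]\le C\|x\|^{-c}\,\mathbf P[x\in I].$$

### 1.5 Strategy of proof

1. **A static event.** A site is never reached if, at some level $p$, it is surrounded by a closed circuit which is itself surrounded by an open one. Let $q(r,R)$ be the probability that no level has such a pair between radii $r$ and $R$. This quantity is submultiplicative (Section 3).

2. **A loss at every scale.** A critical open arm is compatible with such a pair at a slightly subcritical level. This gives Theorem 1.3 (Section 4).

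3. **Scale invariance.** Stability reduces the event to finitely many levels and crossings, to which the near-critical scaling limit applies. This defines an exponent $\zeta$ (Section 5).

4. **Gluing.** Annuli without such pairs can be concatenated at constant cost (Section 6). This gives the matching lower bound on $q$, and also $\zeta<1/4$.

5. **Return to the invasion.** Any other way of trapping a site requires five arms at a site of near-critical weight, which is negligible. Hence $D=2-\zeta$ (Section 7).

### Notations

| | |
|---|---|
| $A(r,R)$ | the annulus $\Lambda_R\setminus\Lambda_r$ |
| $N(r,R)$, $q(r,R)$ | absence of nested pairs in $A(r,R)$, and its probability |
| $f(M)$, $\zeta$ | $\limsup_{r\to\infty}q(r,Mr)$, and its exponent |
| $c,C$ | positive constants which may change from line to line |

## 2. The near-critical coupling

At **level** $p$, a site is open if $u_v\le p$ and closed otherwise. We also say $p$-open and $p$-closed. At level $p-$, the open sites are those with $u_v<p$. On a finite set this agrees with a level slightly below $p$. On $\mathbb Z^2$, closed paths may use diagonal steps.

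A **circuit** in $A(r,R)$ always surrounds $\Lambda_r$. A **crossing** of $A(r,R)$ is a path in the annulus from a neighbour of $\Lambda_r$ to a neighbour of the complement of $\Lambda_R$. There is a crossing of one colour if and only if there is no circuit of the other. Outside Sections 2.1, 3 and 4, the lattice is $\mathbb T$.

### 2.1 Classical estimates

We use the following facts from Kesten's theory [Ke, No]. On either lattice, for all large $\ell$ there are levels $p_\ell^-<p_c<p_\ell^+$ with these properties.

**(P1)** At levels in $[p_\ell^-,p_\ell^+]$, a rectangle of fixed shape and size at most $K\ell$ is crossed in either colour with probability at least $c(K)$. We call this RSW. Together with the Harris inequality, it gives polynomial upper and lower bounds on one-arm probabilities.

**(P2)** For $L\ge\ell$, the probability that a $p_\ell^-$-open path of diameter at least $L/8$ meets $\Lambda_L$ is at most $Ce^{-cL/\ell}$. The same holds for $p_\ell^+$-closed paths.

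**(P3)** The probability of a $p^+_\ell$-open path from $0$ to distance $\ell$ is at most $C\pi(\ell)$.

On $\mathbb T$ we have $p_c=1/2$, and we may take $p^\pm_\ell=\frac12\pm\ell^{-3/4}$. We also use the following estimates on $\mathbb T$ [LSW, SW, No, DGLZ].

**(P4)** We have $\pi(n)=n^{-5/48+o(1)}$. At level $1/2$, the probabilities of two and four alternating arms across $A(r,R)$ are of order $(r/R)^{1/4}$ and $(r/R)^{5/4}$. The probability of three alternating arms in a half-plane is at most $C(r/R)^2$. At any fixed level within $KR^{-3/4}$ of $1/2$, the probability of six disjoint arms, not all of the same colour, is at most $C_K(r/R)^{2+c}$.

### 2.2 Stability and the scaling limit

Fix $K$ and $n$. Call $v$ **grey** if $|u_v-\frac12|\le Kn^{-3/4}$. A **recolouring** is a colouring which agrees with level $1/2$ at all sites that are not grey. A site $v$ is **$s$-important** if, in some recolouring, there are four alternating arms from its neighbours to distance $s$. This event does not depend on $u_v$.

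**Theorem 2.1** ([GPS, Lemma 8.4], combined with (P4)). *For $1\le s\le n$, a given site is $s$-important with probability at most $C_Ks^{-5/4}$.*

Hence the expected number of grey $s$-important sites in $\Lambda_L$ is at most
$$C_K\,n^{-3/4}L^2s^{-5/4}.\tag{2.1}$$

Let $\alpha_4(r)$ be the critical four-arm probability from a site to distance $r$. Set $p_r(\lambda)=\frac12\exp\big(\lambda/(r^2\alpha_4(r))\big)$ for $\lambda\le0$, and $p_r(\lambda)=1-p_r(-\lambda)$ for $\lambda>0$. For $\lambda$ in a bounded set, the derivative of $p_r$ is of order $r^{-3/4}$. A quad is a Jordan domain with two marked disjoint boundary arcs, called its sides.

**Theorem 2.2** ([GPS]). *Let $Q_1,\dots,Q_k$ be polygonal quads and $\lambda_1,\dots,\lambda_k\in\mathbb R$. The joint law of the events that $rQ_i$ has a crossing of a prescribed colour between its sides at level $p_r(\lambda_i)$ converges as $r\to\infty$.*

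In [GPS], Theorem 1.5 gives convergence of the process indexed by $\lambda$, Proposition 9.6 excludes jumps at fixed $\lambda$, and Theorem 9.5 gives convergence of each open crossing probability. Open crossing events are closed in the topology used there, so their indicators converge in probability in a Skorohod coupling. Closed crossings follow by duality.

### 2.3 Absence of cascades

Suppose two arms of one colour join neighbours of $v$ to distance $s$, and are not connected in that colour inside $\Lambda_s(v)\setminus\{v\}$. By planarity, they are separated by two arms of the other colour. This gives the following.

**Lemma 2.3.** *In a recolouring, consider two connected sets of the same colour, each reaching distance $s$ from a grey site $v$ and not containing $v$. If $v$ is not $s$-important, changing its colour does not affect whether the two sets are connected inside a given region containing $\Lambda_s(v)$.*

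**Lemma 2.4.** *Fix $0<\sigma_1<\sigma_2\le1$ and a lattice half-plane $H$ with $0\in\partial H$. For large $n$, the probability that $H\cap A(\sigma_1n,\sigma_2n)$ is crossed by three alternating arms at some level within $Kn^{-3/4}$ of $1/2$ is at most $C_K(\sigma_1/\sigma_2)^{3/2}$.*

**Proof.** First take radii $\rho$ and $L\rho$, with $L$ large and fixed. By (2.1), outside an event of probability $C_{K,L}(\rho/n)^{3/4}$, no grey site of $\Lambda_{L\rho}$ is $\rho/10$-important. Assume this, and suppose the three arms exist at some level.

Let $H'$ be $H$ widened by $\rho/5$. Give the grey sites of $H'\cap A(2\rho,(L-1)\rho)$ their level $1/2$ colours. Treat first those outside $H$, which leaves the arms intact, and then those in $H$, one at a time. The two end pieces of each arm are untouched. By Lemma 2.3, they remain connected in $H'\cap A(\rho,L\rho)$.

We obtain three alternating arms at level $1/2$ across $H'\cap A(2\rho,(L-1)\rho)$, which has probability at most $CL^{-2}$. Thus the original probability is at most $L^{-3/2}$ if $L$ is large and $\rho/n$ is small enough. Multiplying over disjoint annuli gives the lemma. $\square$

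## 3. Trapping as a property of all levels

**Lemma 3.1.** *A site belongs to $S$ if and only if the ordinary invasion takes it at a time when it lies in the infinite component of the uninvaded set.*

**Proof.** A site in a finite component of the uninvaded set has no neighbour in the infinite component. Taking it changes neither the infinite component nor the set of its sites adjacent to the invaded set. When the ordinary invasion takes a site of the infinite component, it takes the lightest adjacent one. By induction, these steps are exactly the steps of the invasion with trapping. There are infinitely many of them, since finite components are exhausted in finite time. $\square$

From now on, "the invasion" means the ordinary one. We will often use this consequence of its definition:

**($*$)** Once the invaded set meets or is adjacent to a connected $p$-open set $W$, only $p$-open sites are taken until all of $W$ has been invaded.

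**Definition 3.2.** A **nested pair** at level $p$ is a $p$-closed circuit $\Xi$ together with a $p$-open circuit $\Gamma$ surrounding it. Let $N(r,R)$ be the event that $A(r,R)$ contains no nested pair at any level, and let $q(r,R)=\mathbf P[N(r,R)]$. For $R\le r$, set $q(r,R)=1$.

By independence, and since the annuli are disjoint,
$$q(r,R)\le q(r,\rho)\,q(\rho,R)\qquad(r<\rho<R).\tag{3.1}$$
Two crossings of opposite colours at level $p_c$ exclude closed circuits at higher levels and open circuits at lower levels. They therefore imply $N(r,R)$. On $\mathbb T$, this gives
$$q(r,R)\ge c\,(r/R)^{1/4}.\tag{3.2}$$

**Lemma 3.3.** *For every $r\ge0$, we have $\mathbf P[x\in S]\le q(r,\|x\|-1)$.*

**Proof.** Suppose there is a nested pair $\Xi,\Gamma$ around $x$, inside $\Lambda_{\|x\|-1}(x)$. To reach $x$, the invasion must meet $\Gamma$ and afterwards $\Xi$. By ($*$), it takes all of $\Gamma$ before any site of $\Xi$. So $x\notin S$, by Lemma 3.1. $\square$

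Call a crossing **ascending** at level $p$ if it consists of a $p$-open path followed by a $p$-closed path. Either part may be empty.

**Lemma 3.4.** *On $\mathbb T$, the event $N(r,R)$ holds if and only if $A(r,R)$ has an ascending crossing at every level.*

**Proof.** Given a nested pair, every crossing meets $\Xi$ and later $\Gamma$, so none is ascending. Conversely, suppose there is no ascending crossing. Then there is no open crossing, so there is an innermost closed circuit $\Xi$. Each of its sites is adjacent to $\Lambda_r$ or to an open path starting next to $\Lambda_r$. Hence no closed path joins $\Xi$ to the outer boundary, and an open circuit surrounds $\Xi$. $\square$

## 4. A loss at every scale

**Proposition 4.1.** *On either lattice, there is $c>0$ such that $q(r,n)\le C_r\,n^{-c}\pi(n)$ for all $r\geq 0$ and $n\ge1$.*

**Proof.** Let $\ell=n^{1-\delta}$, with $\delta>0$ small, and let $p=p_\ell^+$. Let $\mathcal A$ be the event that $A(r,\ell)$ has a $p$-open crossing. By (P2), $A(\ell,n)$ contains a $p$-open circuit except with probability $Ce^{-cn^\delta}$. If it does, then $N(r,n)$ implies $\mathcal A$.

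Take an annulus $A(\rho,8\rho)\subset A(r,\ell)$, with $\rho$ large, and let $\mathcal B_\rho$ be the event that it contains a nested pair. Let $\mathcal F$ be generated by the weights outside this annulus. We claim that
$$\mathbf P[\mathcal A\cap\mathcal B_\rho\mid\mathcal F]\ge c\,\mathbf P[\mathcal A\mid\mathcal F].\tag{4.1}$$
Set $p'=p^-_{\rho/K}$, and consider the following events:

- $E_1$: $A(r,2\rho)$ has a $p$-open crossing.
- $E_2$: $A(4\rho,\ell)$ has a $p$-open crossing.
- $E_3$: $A(\rho,2\rho)$ and $A(4\rho,8\rho)$ both contain $p'$-open circuits.
- $E_4$: $A(\rho,8\rho)$ has a $p$-open crossing, and $A(2\rho,4\rho)$ contains a $p'$-closed circuit.

The crossing in $E_4$ has probability at least $c$, independently of $K$. By (P2), the circuit in $E_4$ has probability close to $1$ for large $K$. Fix $K$ so that $\mathbf P[E_4]\ge c$. By RSW, $\mathbf P[E_3]\ge c$.

The intersection of the four events implies $\mathcal A\cap\mathcal B_\rho$. Given $\mathcal F$ and the weights in $A(2\rho,4\rho)$, all four are decreasing in the remaining weights. Only $E_4$ depends on the weights in $A(2\rho,4\rho)$. The Harris inequality therefore gives
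$$\mathbf P[\mathcal A\cap\mathcal B_\rho\mid\mathcal F]\ge c\,\mathbf P[E_1\cap E_2\mid\mathcal F],$$
and (4.1) follows because $\mathcal A\subset E_1\cap E_2$.

Applying (4.1) successively in disjoint annuli, and then (P3), yields
$$q(r,n)\le C_r\,\ell^{-c}\pi(\ell)+Ce^{-cn^\delta}.$$
Since $\pi(\ell)\le C(n/\ell)^C\pi(n)$, it remains to take $\delta$ small. $\square$

**Proof of Theorem 1.3.** By RSW and the Harris inequality, with probability at least $c\pi(\|x\|)$ the site $x$ is joined at level $p_c$ to a $p_c$-open circuit around the origin. The invasion meets this circuit. Critical clusters are finite, so by ($*$) it then takes $x$. Thus $\mathbf P[x\in I]\ge c\pi(\|x\|)$. Now apply Lemma 3.3 and Proposition 4.1. $\square$

## 5. Scale invariance of the trapping event

Set $f(M)=\limsup_{r\to\infty}q(r,Mr)$. By (3.1), $f(MM')\le f(M)f(M')$. Fekete's lemma and (3.2) give an exponent $\zeta\le1/4$ such that
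$$f(M)\ge M^{-\zeta}\quad(M\ge1),\qquad f(M)=M^{-\zeta+o(1)}\quad(M\to\infty).\tag{5.1}$$
The purpose of this section is to compare the upper and lower limits.

**Proposition 5.1.** *For every $M>1$, we have $\liminf_{r\to\infty}q(r,Mr)\ge f(16M)$.*

Throughout this section, lengths are expressed in units of $r$, and "level $\lambda$" means $p_r(\lambda)$.

### 5.1 Reduction to finitely many levels

**Lemma 5.2.** *For each $\varepsilon>0$ there is a finite set of levels with the following property. For large $r$, outside an event of probability $\varepsilon$, if $A(4,4M)$ contains a nested pair, then $A(3,5M)$ contains one at a level of this set.*

**Proof.** By (P2), for large $\lambda_0$ it is unlikely that $A(4,4M)$ contains an open circuit at level $-\lambda_0$ or a closed circuit at level $\lambda_0$. Choose the grey window, with $n=r$, to contain the levels in $[-\lambda_0,\lambda_0]$.

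By (2.1), the number of grey $\frac12$-important sites in $\Lambda_{4M}$ is tight. Their identity depends only on the grey set and the colours outside it. Given this information, their weights are independent and uniform in the window. For a fine enough grid of levels, therefore, with high probability each grid interval contains the weight of at most one of these sites.

Let $\Xi,\Gamma$ be a nested pair at a level $\lambda$ between consecutive grid levels $\lambda'<\lambda''$. One of the two subintervals determined by $\lambda$ contains no such weight. Suppose it is the upper one.

Raise the level to $\lambda''$, first in $\Lambda_4$, which leaves $\Xi$ intact, and then at the other sites inside $\Gamma$, one at a time. By Lemma 2.3, no step creates an open connection from $\Gamma$ to $\Lambda_3$. So at level $\lambda''$ there is a closed circuit around $\Lambda_3$ inside $\Gamma$.

In the other case, lower the level to $\lambda'$, first outside $\Lambda_{4M}$. In the same way, $\Xi$ does not acquire a closed connection to the outside of $\Lambda_{5M}$. $\square$

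### 5.2 Reduction to finitely many quads

**Lemma 5.3.** *Fix a level $\lambda$ and $L,\sigma,\varepsilon>0$. There is a finite family of polygonal quads such that, for large $r$, the following holds with probability at least $1-\varepsilon$. Whenever $x,x'$, with $\|x-x'\|\ge10\sigma$, are joined by a monochromatic path in $\Lambda_L$, some quad of the family is crossed in the same colour and has its sides within distance $2\sigma$ of $x$ and $x'$ respectively.*

**Proof.** Let $s=\sigma/100$. By RSW and the BK inequality, the number of disjoint monochromatic crossings of any fixed annulus is tight. Hence there is $k$ such that, with probability $1-\varepsilon/2$, every simple monochromatic path in $\Lambda_L$ can be cut into at most $k$ pieces of diameter at most $2s$.

Among all simple paths of the given colour from $x$ to $x'$, choose one, $\gamma$, which needs the fewest such pieces. It stays in $\Lambda_{L+3sk}$. By (P4), we can choose $\delta\ll s$ so that, with probability $1-\varepsilon/2$, no box of radius $10\delta$ in this region has six polychromatic arms to distance $s/2$.

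Let $z_1,z_2\in\gamma$ be within distance $10\delta$ of each other, and at distance at least $\sigma/2$ from $x$ and $x'$. We claim that $\gamma[z_1,z_2]$ has diameter at most $\sigma/4$. Otherwise, $\gamma$ provides four disjoint arms from these points to distance $s$. The points cannot be connected in the colour of $\gamma$ inside $\Lambda_s(z_1)$, since this shortcut would remove at least ten pieces and add one. So two arms of the other colour separate them. This makes six arms, a contradiction.

Tile the plane by regular hexagons of diameter $\delta$. Let $B$ and $B'$ be the unions of the tiles meeting $\Lambda_\sigma(x)$ and $\Lambda_\sigma(x')$. Take a part of $\gamma$ running from $B$ to $B'$ outside both, and let $U$ be the union of the tiles it traverses.

Every closed curve in $U$ is homotopic, avoiding $x$ and $x'$, to a concatenation of subpaths of $\gamma$, each closed up by a segment of length at most $10\delta$. By the claim, none of these winds around $x$ or $x'$. So $U$ surrounds neither $B$ nor $B'$. Filling its holes gives a polygonal Jordan domain, which $\gamma$ crosses from a tile edge of $B$ to a tile edge of $B'$. Only finitely many such quads can arise. $\square$

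### 5.3 Proof of Proposition 5.1

Fix $\varepsilon>0$ and the levels of Lemma 5.2. Let $\sigma$ be small, and take a finite $\sigma$-net of $\Lambda_{17M}$. Let $\mathcal Q$ be the union, over our levels, of the families of Lemma 5.3, with $L=17M$ and total error $\varepsilon$.

Two points of the net are **open-linked** at a given level if they are within distance $20\sigma$, or if some quad of $\mathcal Q$ with its sides within $4\sigma$ of the two points has an open crossing. Define closed links in the same way. Let $E$ be the event that, at each of our levels, there are net points $z_0,z,z_1$ such that:

- $\|z_0\|\le2$ and $\|z_1\|\ge8M$;
- $z_0$ is open-linked to $z$, and $z$ is closed-linked to $z_1$.

By Theorem 2.2, $\mathbf P[E]$ converges as $r\to\infty$. By Lemmas 3.4 and 5.3, $\mathbf P[N(1,16M)\setminus E]\le\varepsilon$.

Suppose that $E$ holds and that $A(3,5M)$ contains a nested pair $\Xi,\Gamma$ at one of our levels. The open link cannot cross $\Xi$, and the closed link cannot cross $\Gamma$. So $\Lambda_{30\sigma}(z)$ meets both circuits. From this box there are six disjoint arms to distance $1/2$: two along each circuit, and one along each link. By (P4), the probability that this occurs for some $z$ and some level of our set is at most $C\sigma^{c}$, which is less than $\varepsilon$ for small $\sigma$.

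With Lemma 5.2, we get $\mathbf P[E\setminus N(4,4M)]\le2\varepsilon$. Therefore
$$f(16M)\le\lim_r\mathbf P[E]+\varepsilon\le\liminf_r q(4r,4Mr)+3\varepsilon.\qquad\square$$

## 6. Gluing annuli

A **block** is an annulus $A(r,R)$ with $R\ge4r$. Let $a$ be the lowest level at which it contains an open circuit, and $b$ the lowest level at which it has an open crossing. Set $\alpha=\min(a,b)$.

### 6.1 Four sets that carry the event

**Lemma 6.1.** *On $N(r,R)$, the block contains connected sets $O,F,O',F'$ with the following properties.*

1. *$O$ and $F$ touch the inner boundary and have diameter at least $r$. They are respectively $\alpha$-open and $(\alpha-)$-closed.*
2. *$O'$ and $F'$ touch the outer boundary and have diameter at least $R/2$. They are respectively $b$-open and $(b-)$-closed.*
3. *$O$ meets $O'$, and $F$ meets $F'$.*
4. *For each $p\in[\alpha,b)$, a $p$-open path followed by a $p$-closed path joins $O$ to $F'$.*

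**Proof.** Let $O'$ be a $b$-open crossing and $F$ an $(a-)$-closed crossing. If $a\ge b$, take $O=O'$ and $F'=F$.

If $a<b$, take an $a$-open circuit $\Gamma$ and a $(b-)$-closed circuit $\Xi$. Let $O$ be the union of $\Gamma$ and the open part of an ascending crossing at level $a$. Let $F'$ be the union of $\Xi$ and the closed part of an ascending crossing at level $b-$. Every crossing meets both circuits. At a level in $[a,b)$, an ascending crossing meets $\Gamma$ in its open part and $\Xi$ in its closed part. All the assertions follow. $\square$

The levels $\alpha$ and $b$ are random, so we need to extend paths at all levels simultaneously. Consider one **end** of the block, that is, its inner or outer boundary, and let $\rho$ be $r$ or $R$ accordingly. Fix $K$ and small $\sigma\gg\sigma'>0$.

**Definition 6.2.** A **leg** is a monochromatic component of the block which touches this end and has diameter at least $\rho/2$, at a level $p$ or $p-$ with $\frac12-K\rho^{-3/4}<p\le\frac12$.

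A **handle** of a leg is one of its sites $z$ on this end, at distance at least $\sigma\rho$ from the corners, with the following property. Given the weights in the block, with probability at least $1/2$ a path in $\Lambda_{\sigma\rho/100}(z)$, of the same colour at the same level, joins $z$ to distance $\sigma'\rho$ from the block.

The end is **flexible** if each leg has two handles at distance at least $\sigma\rho$ from each other.

**Lemma 6.3.** *Given $K$ and $\varepsilon$, one can choose $\sigma,\sigma'$ so that, for large $\rho$, the end is flexible outside an event of probability at most $\varepsilon$. This event depends only on the weights of the block within distance $\rho/4$ of the end.*

**Proof.** Take $1\gg\sigma_1\gg\sigma\gg\sigma'$. Let $\mathcal B$ be the event that, at some level of the window, one of the following occurs.

1. A monochromatic arm goes from distance $\sigma_1\rho$ of a corner to distance $\rho/8$.
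2. Around a point of a side, three alternating arms go from radius $2\sigma\rho$ to radius $\sigma_1\rho/2$, in the half-plane on the block's side.
3. Around a point of a side, three alternating arms go from radius $2\sigma'\rho$ to radius $\sigma\rho/100$, in that half-plane widened by $\sigma'\rho$.

By RSW and Lemma 2.4, these events have probabilities at most $C_K\sigma_1^c$, $C_K\sigma^{-1}(\sigma/\sigma_1)^{3/2}$ and $C_K\sigma'^{-1}(\sigma'/\sigma)^{3/2}$. So we can arrange that $\mathbf P[\mathcal B]\le\varepsilon/2$. Outside an event of the required kind, the conditional probability of $\mathcal B$ given the block is then at most $1/2$.

Assume this, and consider a leg. Its sites on the end avoid the corners, since otherwise 1 would be certain. They form a set of diameter at least $\sigma\rho$. Otherwise, two arms of the opposite colour would flank the leg, and 2 would be certain.

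Finally, suppose such a site $z$ has no extension as in Definition 6.2. Its cluster in $\Lambda_{\sigma\rho/100}(z)$ reaches the boundary of this box and stays in the widened half-plane. A path of the opposite colour separates the cluster from the far side of the box, passing within $\sigma'\rho+1$ of $z$. Thus 3 occurs. Hence every site of the leg on the end is a handle. $\square$

### 6.2 Good blocks

Given constants $t,K,\sigma,\sigma'$, call a block **good** if $N(r,R)$ holds, both ends are flexible, and
$$a>\tfrac12-Kr^{-3/4},\qquad \tfrac12-KR^{-3/4}<b\le\tfrac12-(tR)^{-3/4}.$$
Put $f=1$ on $(0,1]$, and define $f^*(M)=\sup_{s\ge1}s^{-1/2}f(M/s)$. The function $M^{1/2}f^*(M)$ is the running supremum of $M^{1/2}f(M)$.

**Proposition 6.4.** *For each $\delta>0$, the constants can be chosen so that, for every $M\ge4$,*
$$\limsup_{r\to\infty}\mathbf P\big[N(r/2,tMr),\ A(r,Mr)\text{ is not good}\big]\le\delta f^*(2tM).$$

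**Proof.** Write $R=Mr$ and $f^*=f^*(2tM)$, with $t\ge4$. All probabilities below are upper limits as $r\to\infty$, of events intersected with $N(r/2,tR)$.

*The upper bound on $b$.* Let $p_1=\frac12-(tR)^{-3/4}$ and $p_2=\frac12+K_1(tR)^{-3/4}$. Suppose first that $A(r/2,2R)$ contains a $p_2$-closed circuit. Then an ascending crossing at level $p_2$ provides a closed crossing of $A(tR/2,tR)$. This is independent of $N(r/2,tR/2)$. By (P2), the contribution is at most $Ce^{-cK_1^{4/3}}f^*$. Fix $K_1$ so that this is at most $\delta f^*/4$.

Otherwise, $A(r/2,2R)$ has a $p_2$-open crossing. If $b>p_1$, start from level $p_1$ in $A(r,R)$ and level $p_2$ elsewhere. Raise the level in $A(r,R)$ one site at a time. The site $v$ which first creates an open crossing of $A(r/2,2R)$ is grey and $\|v\|/4$-important, for the window with parameters $K_1$ and $n=tR$.

The existence of such a site in $A(2^kr,2^{k+1}r)$ is independent of $N(r/2,2^kr/2)$. By (2.1), the contribution is at most
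$$C_{K_1}\sum_{1\le2^k\le M}\Big(\frac{2^k}{tM}\Big)^{3/4}f(2^k)\le C_{K_1}\sum_{1\le 2^k\le M}\Big(\frac{2^k}{tM}\Big)^{1/4}f^*\le C_{K_1}t^{-1/4}f^*.$$
Fix $t$ so that this is at most $\delta f^*/4$.

*The lower bounds on $a$ and $b$.* Consider an open circuit at level $\frac12-Kr^{-3/4}$ whose innermost site lies in $A(2^kr,2^{k+1}r)$. It contains a path of diameter $2^kr$ inside $\Lambda_{2^{k+2}r}$. The existence of such a path is independent of $N(2^{k+2}r,R)$. By (P2), the total contribution is at most
$$C\sum_{k\ge0}e^{-c2^kK^{4/3}}(2^kt)^{1/2}f^*.$$
Failure of the lower bound on $b$ gives an open crossing of $A(R/2,R)$ at level $\frac12-KR^{-3/4}$, which is independent of $N(r,R/2)$. This contributes at most $Ce^{-cK^{4/3}}t^{1/2}f^*$. Fix $K$ so that these two terms sum to at most $\delta f^*/4$.

*Flexibility.* The exceptional events of Lemma 6.3 are independent of $N(2r,R/2)$. They contribute at most $C\varepsilon t^{1/2}f^*$. Take $\varepsilon$ small. $\square$

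### 6.3 Joining good blocks

**Proposition 6.5.** *Given $t,K,\sigma,\sigma'$, there are $C_0,c>0$ with the following property. Let $A(r_j,R_j)$, $1\le j\le k$, be blocks with $r_{j+1}=C_0R_j$ and $r_1$ large. Condition on their weights, and assume that they are all good. Then, with probability at least $c^{k-1}$, the event $N(r_1,R_k)$ holds and each gap $A(R_j,r_{j+1})$ contains:*

1. *a $\frac12$-open circuit;*
2. *a cycle $H_j$, open at level $\frac12-KR_j^{-3/4}$, which surrounds a deterministic box $D_j$ of side $R_j$ but not the origin, and which is joined to the inner boundary of $A(r_1,R_k)$ at level $b_j$.*

**Proof.** The gaps are disjoint, so consider one of them, $A(R,C_0R)$. Let $O',F',b$ refer to the block inside it, and $O,F,\alpha$ to the block outside it. Put $p_0=\frac12-KR^{-3/4}$ and $p_1=\frac12-(tR)^{-3/4}$. For large $C_0$,
$$p_0<b\le p_1<\alpha<\tfrac12.$$
By flexibility, the legs containing $O'$ and $F'$ have handles at distance at least $\sigma R/2$ from each other. The same holds for $O$ and $F$.

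*Two local events.* A cross consists of a horizontal $3\ell\times\ell$ rectangle and a vertical $\ell\times3\ell$ rectangle with the same centre. Take $\ell=C_1R$, and define the following events in a cross.

- $G_1$: the horizontal rectangle is crossed lengthwise by a $p_1$-closed path, and the vertical one by a $\frac12$-open path.
- $G_2$: the horizontal rectangle is crossed lengthwise by a $\frac12$-closed path, and a $p_0$-open path in the vertical rectangle joins its top to a neighbour of this crossing.

For large $C_1$, the closed crossing in $G_1$ has probability close to $1$ by (P2). So $\mathbf P[G_1]\ge c$. For $G_2$, condition on the lowest closed crossing. The weights above it are still independent and uniform, and RSW supplies the open path. So $\mathbf P[G_2]\ge c$.

*The construction.* Increasing $C_0$ if necessary, place a cross for $G_1$ and, farther out, a cross for $G_2$, both on the positive horizontal axis. Choose a corridor $Z^-$ from the handle of $F'$ to that of $F$, through the two horizontal rectangles. Let $Z^+$ consist of:

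- a corridor from the handle of $O'$ to that of $O$;
- the two vertical rectangles;
- a corridor around the origin, from the top of the first cross to its bottom;
- a corridor from the top of the second cross to the first corridor;
- a ring around a fixed box of side $R$, attached to the first corridor.

Remove the two central squares from $Z^\pm$. The corridors can be chosen with widths at least $cR$, so that $Z^+$ and $Z^-$ are disjoint and contain the boxes of Definition 6.2 around their respective handles.

We require $G_1$, $G_2$, and the four extensions from the handles. We also require $p_0$-open paths along the corridors and the ring of $Z^+$, and $\frac12$-closed paths along $Z^-$ outside the horizontal rectangles. Transversal crossings of the same colours make these paths meet one another and the paths of $G_1,G_2$. To catch the extension from a handle, use a crossing parallel to the boundary of the block, inside the strip that the extension traverses.

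Given the weights in the central squares, every required event is decreasing in the weights of $Z^+$ and increasing in those of $Z^-$. Only $G_1$ and $G_2$ depend on the central squares, and they depend on different ones. By the Harris inequality and RSW, all the events occur with probability at least $c$. This gives assertion 1 and the cycle of assertion 2.

*Ascending crossings.* In gap $j$, the set $O'_j$ is now joined to $O_{j+1}$ at level $\alpha_{j+1}$, and $F'_j$ is joined to $F_{j+1}$ by a $(b_j-)$-closed path. The event $G_2$ provides two adjacent sites. The first is joined to $O_j'$ by a $b_j$-open path, and the second is joined to $F_{j+1}$ by an $(\alpha_{j+1}-)$-closed path.

Since $\alpha_1\le b_1<\alpha_2\le b_2<\cdots$, Lemma 6.1 gives the connection in assertion 2. It also gives an ascending crossing of $A(r_1,R_k)$ at each level $p$:

- If $p<\alpha_1$, follow the closed sets throughout. If $p\ge b_k$, follow the open sets throughout.
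- If $p\in[\alpha_j,b_j)$, follow the open sets to $O_j$, use Lemma 6.1(4), and follow the closed sets from $F'_j$.
- If $p\in[b_j,\alpha_{j+1})$, pass from the open sets to the closed ones at the adjacent sites of gap $j$. $\square$

## 7. Proof of the main theorem

### 7.1 The trapping exponent

**Theorem 7.1.** *We have $5/48<\zeta<1/4$. For every $\varepsilon>0$ there is $r_0$ such that, for $r_0\le r\le R$,*
$$c_\varepsilon(r/R)^{\zeta+\varepsilon}\le q(r,R)\le C_\varepsilon(r/R)^{\zeta-\varepsilon}.\tag{7.1}$$

**Proof.** For the upper bound, choose $M$ with $f(M)<M^{-\zeta+\varepsilon}$ and iterate (3.1).

For the lower bound, fix the constants of Proposition 6.4 with $\delta=1/16$. Call $L$ a *record* if $f(L)\ge f^*(L)/2$. Since $\zeta\le1/4$, the function $L^{1/2}f(L)$ tends to infinity, so there are arbitrarily large records. Take a large one, and put $M=L/(32t)$.

Proposition 5.1 gives $\liminf_rq(r/2,tMr)\ge f(L)$. Also $f^*(2tM)\le4f^*(L)\le8f(L)$. So, for large $r$, the block $A(r,Mr)$ is good with probability at least $f(L)/3$. By Proposition 6.5, for all $k$ and all large $r$,
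$$q\big(r,(C_0M)^kr/C_0\big)\ge(cf(L))^k,\tag{7.2}$$
where $c$ and $C_0$ do not depend on $L$. Since $f(L)\ge L^{-\zeta}$, taking $L$ large gives the lower bound in (7.1). Proposition 4.1 and (P4) now imply $\zeta>5/48$.

Letting $r\to\infty$ and then $k\to\infty$ in (7.2) shows that $f(L)\le CL^{-\zeta}$ for every record $L$. The running supremum of $L^{1/2}f(L)$ is always attained at a record, up to a factor $2$. Hence
$$f^*(L)\le CL^{-\zeta}\qquad\text{for all }L\ge1.\tag{7.3}$$

Suppose that $\zeta=1/4$. Two crossings of opposite colours at level $1/2$ in $A(r/2,tMr)$ have probability at least $c(2tM)^{-1/4}$, and they imply $N(r/2,tMr)$. Apply Proposition 6.4 again, now with $\delta$ small compared with this $c$ and with the constant in (7.3). For every $M\ge4$ and large $r$, with probability at least $c'M^{-1/4}$ the block $A(r,Mr)$ is good and has a $\frac12$-closed crossing.

Let $C_0$ correspond to this new choice of constants, and fix a large $L$. For $M_i=4C_0^i\le L/(4C_0)$, let $E_i$ be the event that:

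- $N(r,Lr)$ holds;
- $A(r,M_ir)$ has a $\frac12$-closed crossing;
- $A(M_ir,C_0M_ir)$ contains a $\frac12$-open circuit.

Proposition 6.5, applied to two blocks, gives $\mathbf P[E_i]\ge cL^{-1/4}$ for large $r$. These events are disjoint, since the closed crossing of $E_{i'}$ excludes the circuit of $E_i$ when $i'>i$. Therefore $f(L)\ge cL^{-1/4}\log L$, contradicting (7.3). $\square$

Set $D=2-\zeta$. Lemma 3.3 and (7.1) give $\mathbf P[x\in S]\le\|x\|^{D-2+o(1)}$, and hence the upper bound on the expected volume. Markov's inequality and the Borel–Cantelli lemma along dyadic $n$ give the almost sure upper bound. It remains to bound the expected volume from below.

### 7.2 From ascending crossings to untrapped sites

Fix $\varepsilon\in(0,1/100)$, and put $\varepsilon'=\varepsilon/100$ and $m=n^\varepsilon$. Build the chain of blocks used in (7.2), starting at $r_1=m$ and ending at a radius $n'=R_k$ of order $n^{1+\varepsilon}$. Choose the record $L$ large enough that the event $\mathcal G$ that all blocks are good and the conclusions of Proposition 6.5 hold satisfies
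$$\mathbf P[\mathcal G]\ge c\,(m/n')^{\zeta+\varepsilon'}.\tag{7.4}$$
Choose $j$ such that gap $j$ lies in $\Lambda_n$ and $R_j\ge cn$. Write $H=H_j$, $b=b_j$ and $p_0=\frac12-KR_j^{-3/4}$.

We first remove three exceptional events. Below, $\rho$ ranges over the values $2^im$ in $[m,n']$.

**(a)** An open path at level $\frac12-(tR_j)^{-3/4}$, of diameter at least $n'/8$, meets $\Lambda_n$.

**(b)** For some $\rho$, an open path at level $\frac12-\rho^{-0.74}$, of diameter at least $\rho$, meets $\Lambda_{2\rho}$.

**(c)** For some $\rho$, a site of $A(\rho,2\rho)$ with weight in $[\frac12-\rho^{-0.74},\frac12]$ has five disjoint arms to distance $\rho^{0.98}$. Three are $\frac12$-open, two have weights at least $\frac12-\rho^{-0.74}$, and four of the five alternate between these types.

By (P2), the probabilities of (a) and (b) decay faster than any power of $n$.

In (c), the four alternating arms make the site $\rho^{0.98}$-important, for the window with $K=1$ at scale $\rho^{0.98}$. By Theorem 2.1, Reimer's inequality [Re], and the bound $\pi(\ell)\le C\ell^{-1/10}$, the probability of (c) at a given $\rho$ is at most
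$$C\rho^{2-0.74}\big(\rho^{0.98}\big)^{-5/4-1/10}\le C\rho^{-1/20}.$$
This event is independent of $N(m,\rho/2)$ and $N(4\rho,n')$. By (7.1), the probability that $N(m,n')$ and (c) both occur is at most $Cm^{-1/20}(m/n')^{\zeta-\varepsilon'}$. This is negligible compared with (7.4).

So the event $\mathcal G'$ that $\mathcal G$ holds and none of (a), (b), (c) occurs still satisfies (7.4).

**Lemma 7.2.** *On $\mathcal G'$, for large $n$ and every $y\in D_j$, the invasion with trapping started from $y$ reaches $\Lambda_{2m}$.*

**Proof.** Run the ordinary invasion from $y$, and let $T$ be the time at which it first takes a site of $\Lambda_{2m}$. Let $\mathcal K_p$ be the set of sites joined to the inner boundary of $A(m,n')$ by a $p$-open path in this annulus. By ($*$), once the invaded set meets or is adjacent to $\mathcal K_p$, only $p$-open sites are taken until time $T$.

The invasion meets $H$, and $H\subset\mathcal K_b$. Subcritical clusters are finite, so $T<\infty$. Moreover, every site outside the interior of $H$ which is taken before $T$ belongs to the $b$-open cluster of $H$. Since (a) fails, this cluster lies in $\Lambda_{n'/2}$.

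Suppose the site taken at time $T$ is trapped. Then the sites invaded earlier contain a circuit around $\Lambda_{2m}$. Rerouting it along $H$, we find a $b$-open circuit $\Gamma$ in $A(2m,n'/2)$ which avoids the interior of $H$ and is invaded before $T$. Here we used that $H$ is invaded before $T$. Indeed, $H$ is $p_0$-open, while block $j$ has no $p_0$-open crossing, so ($*$) applies.

Let $g$ be the heaviest site of $\Gamma$, and let $w=u_g\le b$. An ascending crossing at level $w$ meets $\Gamma$ in its open part, so $\Gamma\subset\mathcal K_w$. The connected set $\Gamma\setminus\{g\}$ is either disjoint from $\mathcal K_{w-}$ or contained in it. In each case we define a set $X$ and a component $Y$ of $\mathcal K_{w-}$.

*Case 1: it is disjoint from $\mathcal K_{w-}$.* Then $g$ is adjacent to a component $Y$ of $\mathcal K_{w-}$. Put $X=\Gamma\setminus\{g\}$.

*Case 2: it is contained in a component $Y$ of $\mathcal K_{w-}$.* The site $g$ is not in the $p_0$-open cluster of $H$. Otherwise $w\le p_0$, so $H\subset\mathcal K_{p_0}$, and block $j$ would have a $p_0$-open crossing. By ($*$), all of $H$ is therefore invaded before $g$. Let $X$ be the set of sites taken before $g$ which are not in the interior of $H$. It is connected and contains $H$. Since $g$ has weight $w$ and is taken before $T$, the set $X$ neither meets nor is adjacent to $\mathcal K_{w-}$.

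In both cases, $X$ and $Y$ are connected, $\frac12$-open, adjacent to $g$, and neither meet nor touch each other. Let $\rho$ be such that $g\in A(\rho,2\rho)$. Both sets reach distance $\rho^{0.98}$ from $g$. Indeed, $Y$ reaches the inner boundary of $A(m,n')$, and $X$ contains either $\Gamma\setminus\{g\}$ or $H$, whose diameter is at least $cn$.

The neighbours of $Y$ outside $Y$ have weights at least $w$. By planarity, they contain two disjoint arms from the neighbours of $g$ which separate $X$ from $Y$. Furthermore, one of $X,Y$ contains two disjoint arms, namely the two directions along $\Gamma$.

Finally, $w\ge\frac12-\rho^{-0.74}$, because $\Gamma$ is $w$-open and (b) fails. So (c) occurs, a contradiction. The site taken at time $T$ is therefore not trapped, and Lemma 3.1 concludes the proof. $\square$

**End of the proof of Theorem 1.2.** Sum over the at least $cn^2$ points $y\in D_j$. By Lemma 7.2 and translation invariance,
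$$cn^2\,\mathbf P[\mathcal G']\le\sum_{y\in D_j}\sum_{x\in\Lambda_{2m}}\mathbf P[x-y\in S]\le Cm^2\,\mathbf E|S\cap\Lambda_{2n}|.$$
Since $n'/m$ is of order $n$, (7.4) gives $\mathbf E|S\cap\Lambda_{2n}|\ge c\,n^{2-\zeta-3\varepsilon}$. Letting $\varepsilon\to0$ completes the proof. $\square$

## 8. Miscellaneous: the value of $D$, typical volume, other lattices

The proof identifies $2-D$ with the exponent $\zeta$ of an event in the near-critical ensemble, but it does not compute it. Our lower bound on the volume is in expectation only.

**Question 8.1.** What is the value of $D$? Does $|S\cap\Lambda_n|=n^{D+o(1)}$ hold almost surely?

On $\mathbb Z^2$ we have proved the polynomial loss, but not the existence of a dimension. Invaded sites there can also trap a region by forming a circuit with diagonal steps, which has no counterpart on $\mathbb T$. We therefore make no claim that $D$ equals the value near $1.82$ observed on the square lattice.
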